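# A sharp phase transition for strong solutions of SDEs with distributional drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when $dX=b(X)\,dt+dW$ has a strong solution if $b$ is a typical sample of a time-independent, self-similar random distribution. For the isotropic Gaussian drift on $\mathbb R^d$ with regularity $H-1<0$ and compressibility $\wp$, a strong solution exists if and only if $4H^2\wp\ge d$. In that case solutions from nearby points coalesce. Otherwise the weak solution is unique in law, but two solutions with the same starting point and the same noise can separate instantly. For anisotropic and non-Gaussian fields, the answer is given by the sign of one eigenvalue, which depends only on the covariance. Incompressible fields in this class never admit a strong solution. This solves a problem of Hess-Childs and Rowan.

## 1. Introduction

Consider

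$$dX_t=b(X_t)\,dt+dW_t,\qquad X_0=x\in\mathbb R^d, \tag{1}$$

where $W$ is a Brownian motion. If $b$ is bounded or suitably integrable, (1) has a unique strong solution [Z, V, KR]. If $b$ is a distribution of regularity $-\beta>-1/2$, it has a unique weak solution [FIR]. Rougher drifts are allowed under structural assumptions [DD, CC, GP].

Issoglio and Russo [IR] based their Feynman–Kac formula for such drifts on a backward equation. They stress that it is solved in the Brownian filtration, whereas only weak solutions of (1) are available. We address the underlying question: when is the solution of (1) a function of $W$?

### Previous results

In dimension one, with $b=V'$, strong well-posedness holds if $V\in C^\gamma$ with $\gamma>1/2$ (Bass–Chen [BC]). It also holds if $V$ is a Brownian path (Hu–Lê–Mytnik [HLM]). For the related equation $d\xi=\sigma(\xi)dW$, Barlow [B] gave nondegenerate counterexamples for all Hölder exponents below $1/2$.

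In higher dimensions, Hess-Childs and Rowan [HR] constructed, for each $\beta\in(0,1/2)$, a drift in $L^\infty_tC^{-\beta}_x$ with a unique weak solution and no strong solution. Luo and Zhao [LZ] gave an example in $L^\infty_tL^d_x$. These drifts are specially designed, depend on time, and are singular only at $t=0$.

Hess-Childs and Rowan [HR, §1.4] pose the "much more ambitious problem" of pathwise nonuniqueness for the generic fields of Armstrong, Bou-Rabee and Kuusi [ABK], which are independent of time and singular everywhere. In the positive direction, I know of no strong existence theorem for everywhere singular drifts in $d\ge2$, apart from systems that reduce to one-dimensional equations.

### Results

Fix $H\in(0,1)$. Solutions are defined in Section 2, up to a possible explosion time. For all the drifts below, a weak solution exists from every point and the law of $(X,W)$ is unique. We write $\mathbf P,\mathbf E$ for probability and expectation with the drift held fixed, and $\mathbb E$ for expectation over the drift. There are two possible behaviours.

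**(S) Strong solutions and coalescence.** For every $x$, pathwise uniqueness holds and there is a strong solution $X^x$. For every $x$ and $t>0$ there is $C$ such that, for all $y$,
$$\mathbf P(X^x_t\ne X^y_t)\le C|x-y|^{1-H}.$$

**(W) Only weak solutions, and splitting.** For every $x$ there are an open ball $U_0\ni x$ and two solutions $X,Y$ from $x$, driven by the same Brownian motion, such that for small $r$,
$$\mathbf E\,\inf\{t:|X_t-Y_t|\ge r\text{ or }X_t\notin U_0\}\le Cr^{2-2H}. \tag{2}$$
Almost surely, $X$ and $Y$ differ somewhere in every interval $[0,t]$, $t>0$. There is no strong solution on any such interval.

Let $\Pi_k=kk^{\mathsf T}/|k|^2$. The *isotropic fractional drift* with compressibility $\wp\in[0,1]$ is the centred stationary Gaussian distribution with spectral density
$$S(k)=c\,|k|^{2-2H-d}\Big(\wp\,\Pi_k+\frac{1-\wp}{d-1}(I-\Pi_k)\Big),\qquad c>0. \tag{3}$$
If $d=1$, then $\wp=1$ and the second term is absent. For $\wp=1$, the drift is the gradient of a fractional Brownian field of index $H$. For $\wp=0$, it is divergence-free.

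**Theorem 1.** *Let $b$ be the isotropic fractional drift. Assume $H>1/2$ or $\wp\in\{0,1\}$. Almost surely,*
$$\text{(S) holds if }\ 4H^2\wp\ge d,\qquad\qquad\text{(W) holds if }\ 4H^2\wp<d.$$

Thus diffusion in a fractional Brownian potential is strongly solvable exactly for $H\ge1/2$ in $d=1$, for $H\ge1/\sqrt2$ in $d=2$, and for $H\ge\sqrt3/2$ in $d=3$. It is never strongly solvable in $d\ge4$. We do not treat $H\le1/2$ with $0<\wp<1$, where defining the generator requires additional data. The whole critical curve lies in the range treated.

Theorem 1 follows from a general criterion. For a matrix field, put $(\operatorname{div}\Psi)_j=\sum_i\partial_i\Psi_{ij}$. Fix $\ell>1$. Let $\Xi_n$, $n\in\mathbb Z$, be independent copies of a random $C^1$ field $\Xi:\mathbb R^d\to\mathbb R^{d\times d}$ satisfying the following conditions.

* **(A1)** $\Xi$ is centred and stationary, has finite range of dependence, and $\|\Xi\|_{C^1(B(0,1))}$ has all moments.
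* **(A2)** $\mathbb E|e\cdot\operatorname{div}\Xi(0)|^2>0$ for every vector $e\ne0$.
* **(A3)** Either $H>1/2$, or $\Xi$ is antisymmetric, or $\Xi$ is a scalar field times $I$.

Set
$$\Psi(x)=\sum_{n\in\mathbb Z}\ell^{-nH}\big(\Xi_n(\ell^nx)-\Xi_n(0)\big),\qquad b=\operatorname{div}\Psi=\sum_{n\in\mathbb Z} b_n, \tag{4}$$
where $b_n$ is the divergence of the $n$th term. Let $S$ be the spectral density of $b$, so that its covariance is $\int e^{ik\cdot x}S(k)\,dk$. Define
$$Q(z)=8\int(1-\cos k\cdot z)\,\frac{S(k)}{|k|^2}\,dk,\qquad \mathcal A=\tfrac12Q(z):\nabla^2,\qquad\theta=2-2H.$$
We show in Section 3 that there is a unique real $\Lambda$ for which
$$\mathcal A\big(|z|^\theta\phi\big)=\Lambda\phi\quad\text{on }\mathbb R^d\setminus\{0\}$$
has a positive solution satisfying $\phi(\ell z)=\phi(-z)=\phi(z)$.

**Theorem 2.** *Assume (A1)–(A3). Almost surely, (S) holds if $\Lambda\le0$, and (W) holds if $\Lambda>0$.*

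**Theorem 3.** *Assume (A1)–(A2), with $\Xi$ antisymmetric. Then (W) holds almost surely, for every $d\ge2$ and $H\in(0,1)$.*

Assumptions (J1), (J2) and (J4) of [ABK] imply the hypotheses of Theorem 3, with $\ell=3$. Any positive molecular diffusivity reduces to (1) by rescaling time. Theorem 3 therefore solves the problem of [HR] for all fields in [ABK].

**Corollary 4.** *Let $d\ge2$.*

1. *For every $\beta\in(0,1/2)$ there is a time-independent, compactly supported, divergence-free $b\in C^{-\beta}\cap\bigcap_{1<q<\infty}H_q^{-\beta}$ for which (1) has no strong solution from any point of the unit ball.*
2. *For every $\gamma\in(0,1)$ there is a time-independent $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$, arbitrarily close to $I$ in $C^\gamma$, for which $d\xi=\sigma(\xi)dW$ has no strong solution from any point of some ball.*

The first statement lies within the class of [FIR, IR]. The second shows that the Yamada–Watanabe theorem [YW] has no analogue in $d\ge2$ at any Hölder exponent below one, even for autonomous, uniformly elliptic equations.

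### Method and credits

Two solutions at distance $r$ need time of order $r^{2-2H}$ to change their separation appreciably. Their common motion crosses distance $r$ in the much shorter time $r^2$. The pair therefore averages the environment, and its separation behaves like the diffusion generated by $\mathcal A$. Proposition 10 proves this with a power-saving error, uniformly in the starting point. That precision also settles the critical case.

The operator $\mathcal A$ is the separation generator of a Kraichnan model, in which the velocity is Gaussian and white in time. For that model the threshold $\wp=d/(2H)^2$ is known from [GV, EV, LR]. What is new is that it governs (1) for an individual frozen drift with additive noise.

We also use Zvonkin's change of variables [Z], a controlled expansion in the spirit of [DD, CC], short-time freezing as in [FP], and a logarithmic cutoff as in [YW].

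### Conventions

We use the operator norm for matrices and write $\mathsf q(M)=MM^{\mathsf T}$. Fix
$$\varepsilon=\frac{H(1-H)}{10},\qquad\delta=\frac{H\varepsilon}{10},\qquad\alpha\in[H-\delta,H),$$
with $\alpha>1/2$ if $H>1/2$. Then $\alpha\ge0.99H$, and
$$2\alpha+\alpha\varepsilon\ge2H+\delta,\qquad\alpha(1-H)\ge5\varepsilon. \tag{5}$$

By (A1) and Borel–Cantelli, on every ball and for every $\eta>0$, both $\Xi_n(\ell^nx)$ and $(\nabla\Xi_n)(\ell^nx)$ are almost surely $O(\ell^{\eta|n|})$. Hence the series for $\Psi$ converges almost surely in $C^\alpha_{\rm loc}$.

## 2. Solutions and harmonic charts

In this section $\Psi\in C^\alpha_{\rm loc}$ is deterministic and of one of the three types in (A3). We use two standard facts about $C^s=B^s_{\infty,\infty}$ [BCD, Chapter 2].

* For $\gamma\in(1/2,1)$, the Young product $C^\gamma\times C^{\gamma-1}\to C^{\gamma-1}$ is bounded. It is local, associative, and satisfies the Leibniz rule.
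* For $\gamma\in(0,1)$, the operator $\nabla\Delta^{-1}$ is bounded from elements of $C^{\gamma-1}$ supported in a fixed ball to $C^\gamma(\mathbb R^d)$.

Let $g$ be locally Hölder and let $f\in C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$, with $\gamma>1/2$ if $H>1/2$. We write $Lf=g$ if, in distributions,
$$\begin{aligned}
\tfrac12\Delta f+b\cdot\nabla f&=g&&\text{when }H>1/2,\\
\operatorname{div}\big((\tfrac12I+\Psi)\nabla f\big)&=g&&\text{when }\Psi\text{ is antisymmetric},\\
\tfrac12\operatorname{div}(e^{2V}\nabla f)&=e^{2V}g&&\text{when }\Psi=VI.
\end{aligned}$$
These definitions agree when more than one applies.

**Definition.** A *solution* of (1) consists of a Brownian motion $W$ for a filtration satisfying the usual conditions, and a continuous adapted process $X$ in $\mathbb R^d\cup\{\infty\}$, started at $x$ and absorbed at $\infty$, with the following property. Whenever $Lf=g$ on an open set $O$,
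$$df(X_t)=g(X_t)\,dt+\nabla f(X_t)\cdot dW_t$$
on every stochastic interval during which $X$ stays in a compact subset of $O$. The solution is *strong* if $X$ is adapted to the completed filtration of $W$.

**Lemma 5.** *Every point is the centre of an arbitrarily small open ball $U$ with the following property. There is a $C^1$ diffeomorphism $\Phi$ of $\mathbb R^d$ such that*
$$J:=D\Phi\in C^\alpha(\mathbb R^d),\qquad|J-I|\le\tfrac14,\qquad L\Phi=0\text{ in }U.$$
*While $X$ is in $U$, it is a solution if and only if*
$$d\Phi(X_t)=J(X_t)\,dW_t. \tag{6}$$

We call $(U,\Phi)$ a *chart*.

*Proof.* Take the point to be $0$. Let $\chi$ be a smooth cutoff supported in $B(0,2)$ and equal to one on $B(0,1)$. In the coordinate $y=x/\varrho$, we may replace the potential by $\chi(y)(\Psi(\varrho y)-\Psi(0))$, whose $C^\alpha$ norm is $O(\varrho^\alpha)$. So we may assume that $U=B(0,1)$ and that $\Psi$ is small and supported in $B(0,2)$.

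*Divergence form.* There are a function $m$ close to $1$ and a matrix $a$ close to $\frac12I$ in $C^\alpha$, with $a+a^{\mathsf T}=mI$, such that
$$Lf=g\iff\operatorname{div}(a\nabla f)=mg.$$
This is immediate in the antisymmetric and scalar cases. If $H>1/2$, solve $m=1+2\Delta^{-1}\operatorname{div}(mb)$ by a Neumann series in $C^\alpha$, and put
$$a_{ij}=\tfrac12m\,\delta_{ij}+\partial_i\Delta^{-1}(mb_j)-\partial_j\Delta^{-1}(mb_i).$$
Then $\operatorname{div}a=mb$, and the Leibniz rule gives the equivalence.

*The chart.* Put $E=\chi(2a-I)$. Solve
$$F^k=e_k-\nabla\Delta^{-1}\operatorname{div}(EF^k)$$
by another Neumann series. Then $F^k=\nabla\Phi^k$ for a function satisfying $\operatorname{div}((I+E)\nabla\Phi^k)=0$. Thus $L\Phi=0$ in $U$. Moreover $\|J-I\|_{C^\alpha}=O(\varrho^\alpha)$ in the rescaled coordinate, so $\Phi$ is a global diffeomorphism.

*The equivalence.* Every solution satisfies (6). Conversely, let $Lf=g$ on an open subset of $U$, and put
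$$\tilde f=f\circ\Phi^{-1},\qquad\tilde a=\frac{JaJ^{\mathsf T}}{\det J}\circ\Phi^{-1},\qquad\tilde g=\frac{mg}{\det J}\circ\Phi^{-1}.$$
Changing variables in the weak formulations gives $\operatorname{div}(\tilde a\nabla\tilde f)=\tilde g$ and, because $L\Phi=0$, also $\operatorname{div}\tilde a=0$.

On a small ball, Schauder theory [GT, Theorem 6.13] gives a $C^2$ solution of $\tilde a:\nabla^2w=\tilde g$, continuous up to the boundary and equal to $\tilde f$ there. Then $\operatorname{div}(\tilde a\nabla(w-\tilde f))=0$. Testing with $(\pm(w-\tilde f)-\eta)_+$, $\eta>0$, gives $w=\tilde f$. Therefore $\tilde f\in C^2$ and
$$\tfrac12JJ^{\mathsf T}:(\nabla^2\tilde f)\circ\Phi=g.$$
Itô's formula for $\tilde f(\Phi(X))$ completes the proof. ∎

**Proposition 6.** *A solution exists from every point, and the law of $(X,W)$ is unique.*

*Proof.* In a chart, $\xi=\Phi(X)$ solves $d\xi=\sigma(\xi)dW$ with $\sigma=J\circ\Phi^{-1}$. This coefficient is bounded, continuous and uniformly invertible, so weak existence and uniqueness in law hold [SV, Chapter 7]. The identity $dW=\sigma(\xi)^{-1}d\xi$ gives uniqueness of the joint law. Patch along successive exit times from a locally finite family of charts. These times cannot accumulate in a bounded region, since the coefficients in each chart are bounded. ∎

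The charts depend continuously on $\Psi$. Consequently our solution is, locally, the limit in law of the classical solutions with mollified drift, as is the virtual solution of [FIR]. The proofs below do not use this observation.

## 3. The operator $\mathcal A$

By (A1), each $b_n$ has a spectral density $S_n$. Since $b_n$ is the divergence of a stationary field of size $\ell^{-nH}$,
$$\int_{|k|\le K}\operatorname{tr}S_n\le C\ell^{-2nH}\min(\ell^{2n},K^2).$$
Summing gives
$$\int_{|k|\le K}\operatorname{tr}S\le CK^{2-2H},\qquad K>0. \tag{7}$$
Hence $Q$ is well defined and $|Q(z)|\le C|z|^{2H}$. It is real, symmetric and even, and $Q(\ell z)=\ell^{2H}Q(z)$. For $z\ne0$ it is positive definite, by (A2) and because $1-\cos k\cdot z>0$ for almost every $k$. Writing a difference of cosines as a product of sines, Cauchy–Schwarz gives
$$|Q(z)-Q(z')|\le C|z+z'|^H|z-z'|^H.$$

Let $\mathbb M$ be the quotient of $\mathbb R^d\setminus\{0\}$ by $z\mapsto\ell z$ and $z\mapsto-z$. It is a compact connected manifold, also when $d=1$. For $\kappa>0$,
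$$\mathcal A_\kappa\phi=|z|^{\theta-\kappa}\mathcal A(|z|^\kappa\phi)$$
defines a uniformly elliptic operator on $\mathbb M$ with $C^H$ coefficients. For large $\mu$, the resolvent $(\mu-\mathcal A_\kappa)^{-1}$ is compact and strongly positive on $C^H(\mathbb M)$. By the Krein–Rutman theorem, there is a unique eigenvalue $\lambda(\kappa)$ with a positive eigenfunction $\phi_\kappa\in C^{2,H}(\mathbb M)$. Put $f_\kappa=|z|^\kappa\phi_\kappa$ and $f_\kappa(0)=0$. Then
$$f_\kappa\asymp|z|^\kappa,\qquad\mathcal Af_\kappa=\lambda(\kappa)|z|^{-\theta}f_\kappa,\qquad\Lambda=\lambda(\theta). \tag{8}$$

**Lemma 7.**

1. *If $\Lambda\le0$, then $\lambda(\theta/2)<0$.*
2. *If $\Lambda=0$, then $\lambda(\kappa)>0$ for every $\kappa>\theta$.*
3. *If $\operatorname{div}b=0$, then $\Lambda>0$.*

*Proof.* Write $f=f_\theta$. For $s>0$,
$$\mathcal A(f^s)=s\Lambda|z|^{-\theta}f^s+\tfrac12s(s-1)f^{s-2}\,\nabla f\cdot Q\nabla f.$$
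Put $\kappa=s\theta$ and $w=\phi_\theta^s/\phi_\kappa>0$. We have
$$\mathcal A_\kappa(\phi_\theta^s)=\phi_\kappa\big(\mathcal Bw+\lambda(\kappa)w\big),$$
where $\mathcal B$ is elliptic and has no zeroth-order term.

For part 1, take $s=1/2$. The left side is nonpositive and not identically zero. If $\lambda(\kappa)\ge0$, the same is true of $\mathcal Bw$, contradicting the strong maximum principle on $\mathbb M$. Part 2 follows with $s>1$ and the signs reversed.

For part 3, the identity $k^{\mathsf T}S(k)=0$ gives $\operatorname{div}Q=0$ in distributions. Thus $\mathcal Af=\frac12\operatorname{div}(Q\nabla f)$ away from zero. Test against $(1-f)_+$, multiplied by a cutoff that removes a ball of radius $\eta$ around zero. Since $|Q\nabla f|\le C|z|$, the derivative of the cutoff contributes $O(\eta^d)$. Letting $\eta\to0$ gives
$$\Lambda\int(1-f)_+\,\phi_\theta\,dz=\tfrac12\int_{\{f<1\}}\nabla f\cdot Q\nabla f\,dz>0.\qquad∎$$

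In particular, **Theorem 3 follows from Theorem 2**.

**Proof of Theorem 1 from Theorem 2.** Let $\varphi\in C_c^\infty$ be radial and nonzero, and let $\mathcal W$ be white noise on $\mathbb R^d\times(0,\infty)$. The fields
$$V_n(x)=\int_{2^{-n-1}}^{2^{-n}}\int_{\mathbb R^d}s^{H-(d+1)/2}\,\varphi\Big(\frac{x-y}{s}\Big)\,\mathcal W(dy\,ds)$$
are independent, smooth, stationary and of finite range. The law of $V_n$ is that of $2^{-nH}V_0(2^n\cdot)$. The Gaussian field $V=\sum_n(V_n-V_n(0))$ is $H$-self-similar with stationary isotropic increments. It is therefore a fractional Brownian field, with spectral density proportional to $|k|^{-d-2H}$.

Let $A$ be antisymmetric, with further independent copies of $V$ above the diagonal. A constant multiple of
$$\Psi=\sqrt\wp\,VI+\sqrt{(1-\wp)/(d-1)}\,A$$
gives (3) and satisfies (A1)–(A3) with $\ell=2$.

Let $\mathcal N$ be a standard Gaussian vector. Polar coordinates give, for positive constants $c_i$,
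$$\int\frac{1-\cos k\cdot z}{|k|^{d+2H}}\,\Pi_k\,dk=c_1\mathbb E\big[|\mathcal N\cdot z|^{2H}\mathcal N\mathcal N^{\mathsf T}\big]=c_2|z|^{2H}(I+2H\Pi_z).$$
The last step uses $\mathbb E|\mathcal N_1|^{2H+2}=(2H+1)\mathbb E|\mathcal N_1|^{2H}$. This identity and its trace yield
$$\operatorname{tr}Q(z)=c_3(d+2H)|z|^{2H},\qquad Q(z):\Pi_z=c_3(1+2H\wp)|z|^{2H}.$$
Since $\nabla^2|z|^\theta=\theta|z|^{-2H}(I-2H\Pi_z)$, we obtain
$$\Lambda=\mathcal A|z|^\theta=\tfrac12c_3\theta\,(d-4H^2\wp).\qquad∎$$

The rest of the paper proves Theorem 2 and Corollary 4.

## 4. Averaging the environment

Multiply the fundamental solution of $-\frac12\Delta$ by a smooth cutoff that is supported in $B(0,1)$ and equals one near zero. Call the result $\Gamma$. Then $-\frac12\Delta\Gamma$ is the Dirac mass minus a function $\omega\in C_c^\infty$. Define
$$G=D(\Gamma*b),\qquad G_{ij}=\partial_j\Gamma*b_i.$$
This field is stationary and belongs to $C^\alpha_{\rm loc}$. We write $G[x,z]=G(x)-G(x-z)$, and similarly for other fields.

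A *bump at $(x,s)$* is a $C^1$ function $\psi$ supported in $B(x,s)$ with $|\nabla\psi|\le s^{-d-1}$. An annular partition of unity gives $\nabla\Gamma=\sum_{j\ge0}K_j$, where $K_j$ is supported in $B(0,\ell^{-j})$ and $|\nabla^iK_j|\le C\ell^{j(d-1+i)}$ for $i\le2$. With $s=\ell^{-j}$, it follows that, componentwise,
$$\begin{gathered}
K_j(x-\cdot)\text{ is }Cs\text{ times a bump at }(x,s),\\
K_j(x-\cdot)-K_j(y-\cdot)\text{ is }C|x-y|\text{ times a bump at }(x,2s)\quad\text{if }|x-y|\le s.
\end{gathered} \tag{9}$$

Let $\mathsf p_h$ be the density of $W_h$. From now on,
$$r=|z|,\qquad h=r^{2-H/2}.$$

**Lemma 8.** *Almost surely, for every compact $\mathcal K$ there is $C$ such that*
$$\mathcal E(x,z):=\int_{|u|\le1}\mathsf p_h(u)\,\mathsf q(G[x+u,z])\,du-Q(z)$$
*satisfies $|\mathcal E(x,z)|\le Cr^{2H+\delta}$ for all $x\in\mathcal K$ and $0<r\le1/2$.*

*Proof.* Here $\|\cdot\|_p$ denotes moments over the environment, with $p\ge2$ arbitrary.

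*Step 1: the mean.* Since $\frac12|k|^2\hat\Gamma=1-\hat\omega$, (7) gives
$$\mathbb E\,\mathsf q(G[x,z])=8\int(1-\cos k\cdot z)\,|1-\hat\omega(k)|^2\frac{S(k)}{|k|^2}\,dk=Q(z)+O(r^2).$$

*Step 2: a finite-range approximation.* Let $\psi$ be a bump at scale $s$. Estimating directly or integrating by parts gives
$$\|\langle b_n,\psi\rangle\|_p\le C\ell^{-nH}\min(\ell^n,s^{-1}).$$
Write $G=\sum_{n\in\mathbb Z,\,j\ge0}G_{n,j}$, where $G_{n,j}=b_n*K_j^{\mathsf T}$. By (9),
$$\|G_{n,j}[x,z]\|_p\le C\min(r,\ell^{-j})\,\ell^{-nH}\min(\ell^n,\ell^j).$$
The sum of these bounds over $n$ is at most $C\min(r,\ell^{-j})\ell^{j(1-H)}$. The full sum is at most $Cr^H$.

Choose an integer $m\ge0$ with $R:=\ell^{-m}\asymp r^{1-H/8}$, and put $G'=\sum_{n,j\ge m}G_{n,j}$. The omitted terms with $j<m$ contribute at most $CrR^{H-1}$. Those with $n<m\le j$ contribute at most $Cr\log(1/r)R^{H-1}$. Hence
$$\|(G-G')[x,z]\|_p\le Cr^{H+\varepsilon},\qquad\|\mathsf q(G[x,z])-\mathsf q(G'[x,z])\|_p\le Cr^{2H+\varepsilon}.$$

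*Step 3: concentration.* The stationary field $\mathsf q(G'[\cdot,z])$ has range of dependence $CR$ and $L^p$ norm at most $Cr^{2H}$. Subtract its mean and split its integral against $\mathsf p_h$ into cubes of side $R$. The resulting centred variables fall into a bounded number of independent families.

The Gaussian masses $\mu_i$ of the cubes satisfy $\sum\mu_i\le1$ and $\mu_i\le C(R/\sqrt h)^d$. The Marcinkiewicz–Zygmund inequality bounds the $L^p$ norm of the sum by
$$Cr^{2H}\Big(\sum_i\mu_i^2\Big)^{1/2}\le Cr^{2H+H/16}.$$
The Gaussian mass outside the unit ball is $O(r^{10})$. Combining the three steps, we have, uniformly in $x$,
$$\|\mathcal E(x,z)\|_p\le C_p\,r^{2H+\varepsilon/2}.$$

*Step 4: all points.* In $\mathcal K\times\{2^{-i-1}\le|z|\le2^{-i}\}$, choose a net of mesh $2^{-4i/\alpha}$ with $O(2^{8di/\alpha})$ points. Since $\delta<\varepsilon/2$, Markov's inequality with large $p$ and Borel–Cantelli give the claimed bound on these nets.

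Moving to the nearest net point changes $\mathcal E$ by $O(r^3)$. Indeed, $G$ and $Q$ are locally $\alpha$-Hölder, and $\|\partial_r\mathsf p_{h(r)}\|_{L^1}\le C/r$. A countable exhaustion by compact sets finishes the proof. ∎

**From now on, fix an environment for which $\Psi\in C^\alpha_{\rm loc}$ and Lemma 8 holds.** Constants may depend on it.

**Lemma 9.** *Let $(U,\Phi)$ be a chart. Uniformly for $x$ in a compact subset of $U$ and small $r$,*
$$J[x,z]=J(x)\,G[x,z]+O(r^{\alpha+\varepsilon}), \tag{10}$$
$$\int\mathsf p_h(u)\,\mathsf q(J[x+u,z])\,du=J(x)Q(z)J(x)^{\mathsf T}+O(r^{2H+\delta}). \tag{11}$$

*Proof.* Consider the vector-valued distribution $R_x=\frac12\Delta\Phi+J(x)b$. We claim that
$$|\langle R_x,\psi\rangle|\le Cs^{2\alpha-1}\quad\text{for every bump }\psi\text{ at }(x,s),\ s\le2. \tag{12}$$
Since $R_x$ is the divergence of a locally bounded field, only small $s$ need consideration. We may thus assume $B(x,2s)\subset U$. Let $f$ be a component of $\Phi$. The corresponding component of $R_x$ is $\frac12\Delta f+b\cdot\nabla f(x)$.

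* If $H>1/2$, this equals $-b\cdot(\nabla f-\nabla f(x))$. After rescaling $B(x,2s)$ to unit size, both $\Psi-\Psi(x)$ and $\nabla f-\nabla f(x)$ have $C^\alpha$ norm $O(s^\alpha)$. The Young product estimate gives (12).
* If $\Psi$ is antisymmetric, it equals $-\operatorname{div}\big((\Psi-\Psi(x))(\nabla f-\nabla f(x))\big)$. Integration by parts gives (12).
* If $\Psi=VI$, then (12) follows because the field
$$\tfrac12e^{2(V-V(x))}\nabla f=\tfrac12\nabla f+(V-V(x))\nabla f(x)+O(|\cdot-x|^{2\alpha})$$
is divergence-free.

By the definition of $\Gamma$,
$$J-J(x)G=\omega*J-\sum_{j\ge0}R_x*K_j^{\mathsf T}.$$
Take the difference of the values at $x$ and $y=x-z$. The smooth term contributes $O(r)$. For $s=\ell^{-j}>r$, (9) and (12) bound the $j$th term by $Crs^{2\alpha-1}$.

For $s\le r$, estimate the two values separately. At $y$, use $R_x=R_y+(J(x)-J(y))b$ and the bound $|\langle b,\psi\rangle|\le Cs^{\alpha-1}$ for bumps at scale $s$. The $j$th term is at most $C(s^{2\alpha}+r^\alpha s^\alpha)$. Summing over $j$ gives
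$$C\big(r^{2\alpha}+r\log(1/r)\big)\le Cr^{\alpha+\varepsilon},$$
which proves (10).

In (11) and in Lemma 8, the region $|u|>\sqrt r$ contributes $O(r^{10})$. On its complement, (10) and the Hölder continuity of $J$ give
$$J[x+u,z]=J(x)G[x+u,z]+O(r^{\alpha+\varepsilon}).$$
Both increments are $O(r^\alpha)$. Now (11) follows from Lemma 8 and (5). ∎

## 5. One step of the two-point motion

Fix a chart $(U,\Phi)$ and an open ball $U_0$ with $\overline{U_0}\subset U$. Let $X,Y$ satisfy (6) with the same $W$ while they are in $U$, and put $Z=X-Y$. Suppose that $X_0=x\in U_0$ and $Z_0=z\ne0$. A *step* consists of running the pair until
$$\tau=t_r\wedge\inf\{s:|Z_s-z|\ge r^{1+\varepsilon}\text{ or }|X_s-x|\ge r^{1-H}\},\qquad t_r=r^{\theta+4\varepsilon}.$$
For small $r$, both processes stay in a fixed compact subset of $U$ during a step.

With all norms taken on $B(z,r/2)$, define
$$[f]_z=r\|\nabla f\|_\infty+r^2\|\nabla^2f\|_\infty+r^{2+H}[\nabla^2f]_{C^H}.$$
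By scaling, $[f_\kappa]_z\le Cr^\kappa$.

**Proposition 10.** *There are $r_0,C>0$ such that, for every such pair with $0<r\le r_0$ and every $f\in C^{2,H}(B(z,r/2))$, we have $t_r/2\le\mathbf E\tau\le t_r$ and*
$$\big|\mathbf Ef(Z_\tau)-f(z)-t_r\,\mathcal Af(z)\big|\le C\,t_r\,r^{\delta-\theta}\,[f]_z. \tag{13}$$
*The same statements hold conditionally for a step started at a stopping time.*

*Proof.* Write $t=t_r$. In this proof, $\|\cdot\|_p$ denotes moments under $\mathbf P$.

*Part 1: a martingale approximation.* Set
$$M_s=J(x)^{-1}\int_0^{s\wedge\tau}\big(J(X_v)-J(Y_v)\big)\,dW_v.$$
For $s\le\tau$, the segment from $Y_s$ to $X_s$ lies within $3r^{1-H}$ of $x$. By (5),
$$\Phi(X_s)-\Phi(Y_s)=J(x)Z_s+O(r^{1+5\varepsilon}).$$
Equation (6) therefore gives
$$Z_s=z+M_s+O(r^{1+5\varepsilon}),\qquad s\le\tau. \tag{14}$$
Since $\Phi$ is bi-Lipschitz, the Burkholder–Davis–Gundy inequality yields
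$$\|M_\tau\|_p\le C_pr^\alpha\sqrt t\le C_pr^{1+2\varepsilon-\delta},\qquad\|X_\tau-x\|_p\le C_pr^{1-H+2\varepsilon}. \tag{15}$$
If $\tau<t$, then $|M_\tau|\ge r^{1+\varepsilon}/2$ or $|X_\tau-x|=r^{1-H}$. Taking $p$ large gives
$$\mathbf P(\tau<t)\le Cr^{10}. \tag{16}$$
This proves the bounds on $\mathbf E\tau$.

*Part 2: the covariance.* We show that
$$\mathbf E[M_\tau M_\tau^{\mathsf T}]=t\,Q(z)+O(t\,r^{2H+\delta}). \tag{17}$$
Put $F(w)=\mathsf q(J[w,z])$. For all $w,w'\in\mathbb R^d$,
$$|F(w)|\le Cr^{2\alpha},\qquad|F(w)-F(w')|\le Cr^\alpha|w-w'|^\alpha. \tag{18}$$
For $s\le\tau$, we have $|Y_s-(X_s-z)|\le r^{1+\varepsilon}$. Hence
$$\mathsf q\big(J(X_s)-J(Y_s)\big)=F(X_s)+O(r^{2\alpha+\alpha\varepsilon}). \tag{19}$$

Recall that $h=r^{2-H/2}$. Our choice of exponents gives
$$h\le r^Ht,\qquad h^{(1+\alpha)/2}\le r^{1+\varepsilon}.$$
Fix $s\in[h,t]$ and put $u=s-h$. On $\{s\le\tau\}$, equation (6) and Taylor's formula for $\Phi$ give
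$$J(X_u)\big(X_s-X_u-(W_s-W_u)\big)=\int_u^s\big(J(X_v)-J(X_u)\big)\,dW_v+O(|X_s-X_u|^{1+\alpha}).$$
Stopping the integral at $\tau$ and using Itô's isometry, we obtain
$$\mathbf E\big[\mathbf 1_{\{s\le\tau\}}|X_s-X_u-(W_s-W_u)|\big]\le Ch^{(1+\alpha)/2}\le Cr^{1+\varepsilon}.$$
Use (18) and Jensen's inequality to replace $X_s$. Then use (16) to change the indicator. This gives
$$\mathbf E[\mathbf 1_{\{s\le\tau\}}F(X_s)]=\mathbf E[\mathbf 1_{\{u\le\tau\}}F(X_u+W_s-W_u)]+O(r^{2\alpha+\alpha\varepsilon}).$$

The increment $W_s-W_u$ is independent of the past at time $u$ and has density $\mathsf p_h$. We can therefore apply (11) at $X_u$. On $\{u\le\tau\}$, we also have $J(X_u)=J(x)+O(r^{5\varepsilon})$. By (5) and (16),
$$\mathbf E[\mathbf 1_{\{s\le\tau\}}F(X_s)]=J(x)Q(z)J(x)^{\mathsf T}+O(r^{2H+\delta}).$$
Integrate over $s\in[h,t]$ and use (19). The interval $[0,h]$ contributes $O(hr^{2\alpha})=O(tr^{2H+\delta})$. Itô's isometry now gives (17).

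*Part 3: Taylor expansion.* For small $r$, both $Z_\tau$ and $z+M_\tau$ lie in $B(z,r/2)$. Since $\mathbf EM_\tau=0$, (14) and (15) imply
$$\mathbf Ef(Z_\tau)=f(z)+\tfrac12\nabla^2f(z):\mathbf E[M_\tau M_\tau^{\mathsf T}]+O\Big([f]_z\big(r^{5\varepsilon}+r^{(2+H)(2\varepsilon-\delta)}\big)\Big).$$
Both exponents in the error are at least $4\varepsilon+\delta$, and $r^{4\varepsilon+\delta}=t\,r^{\delta-\theta}$. Substituting (17) proves (13).

All constants are uniform in the starting points. The same proof applies with conditional expectations at a stopping time. ∎

In the next two sections we decrease $r_0$ when necessary. We always take $r_0^\varepsilon\le1/2$.

## 6. The case $\Lambda\le0$

### Pathwise uniqueness

Put $f=f_\theta$ if $\Lambda<0$, and $f=f_\theta-f_{\theta+\delta/2}$ if $\Lambda=0$. By (8) and Lemma 7, for $0<r\le2r_0$,
$$f(z)\asymp r^\theta,\qquad[f]_z\le Cr^\theta,\qquad\mathcal Af(z)\le-cr^{\delta/2}.$$
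Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to one on $(-\infty,1]$ and zero on $[2,\infty)$. For $N\ge1$, define
$$\chi_N(z)=\chi\big(N^{-1}\log(1/|z|)\big),\qquad f^N=\chi_Nf.$$
The function $f^N$ vanishes for $|z|\le\rho:=e^{-2N}$. Since $|\nabla^i\chi_N|\le C/(Nr^i)$ for $i=1,2,3$, and $2H+\theta=2$, we have
$$[f^N]_z\le Cr^\theta,\qquad\mathcal Af^N\le-c\chi_Nr^{\delta/2}+C/N,$$
with constants independent of $N$.

The error in (13) is at most $Ct_rr^\delta$. If $r\ge e^{-N}$, then $\chi_N=1$ and the negative term absorbs this error, provided $r_0$ is small. If $r<e^{-N}$, then $r^\delta\le C/N$. Thus every step satisfies
$$\mathbf Ef^N(Z_\tau)-f^N(z)\le\frac CN\,\mathbf E\tau. \tag{20}$$

Let $X,Y$ be solutions with the same noise and the same starting point in $U_0$. Fix $T>0$ and $r_1\in(0,r_0]$, and take $N$ so large that $\rho<r_1$. Define stopping times recursively, starting with $T_0=0$. Stop at the first index $\nu$ for which
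$$T_\nu\ge T,\qquad X_{T_\nu}\notin U_0,\qquad\text{or}\qquad|Z_{T_\nu}|\ge r_1.$$
For $n<\nu$, obtain $T_{n+1}$ as follows.

* If $|Z_{T_n}|\ge\rho$, perform one step.
* Otherwise, wait until $|Z|=\rho$, or $X$ leaves $U_0$, or time $T$ is reached.

A waiting period does not change $f^N(Z)$, and it is followed by a step or by stopping. All $T_n$ are at most $T+1$, and each step has conditional expected duration at least $t_\rho/2$. Hence $\nu<\infty$ almost surely. Summing (20) and using bounded convergence gives
$$\mathbf Ef^N(Z_{T_\nu})\le C(T+1)/N.$$

We have $|Z|<2r_1$ throughout $[0,T_\nu]$. Suppose that $|Z|$ reaches $2r_1$ before time $T$ and before $X$ leaves $U_0$. The recursion must then have stopped because $|Z_{T_\nu}|\ge r_1$. This event therefore has probability at most $C(T+1)/(Nr_1^\theta)$. Let $N\to\infty$, then $r_1\to0$ and $T\to\infty$. We conclude that $X=Y$ until they leave $U_0$.

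For an arbitrary pair with the same starting point and noise, put $T_*=\inf\{t:X_t\ne Y_t\}$. On $\{T_*<\infty\}$ we have $X_{T_*}=Y_{T_*}\in\mathbb R^d$. Cover $\mathbb R^d$ by countably many balls $U_0$ and apply the preceding argument at $T_*$. It shows that the solutions agree for a positive time after $T_*$. Hence $T_*=\infty$ almost surely.

This proves pathwise uniqueness. By Lemma 5, being a solution is expressed by countably many local Itô equations. Proposition 6 and the Yamada–Watanabe argument [YW] therefore give a strong solution from every point.

### Coalescence

Fix $x\in U_0$. It suffices to consider $0<|x-y|<r_0$. Take $X=X^x$, $Y=X^y$, and now put $f=f_{\theta/2}$. By Lemma 7 and (13), every step satisfies
$$\mathbf Ef(Z_\tau)-f(z)\le t_r\,r^{-\theta/2}(-c+Cr^\delta)\le-c't_r.$$
Perform successive steps until the first index $\nu\le\infty$ for which $X_{T_\nu}\notin U_0$ or $|Z_{T_\nu}|\ge r_0$. Then
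$$f(Z_{T_{n\wedge\nu}})+c'\sum_{i<n\wedge\nu}|Z_{T_i}|^{\theta+4\varepsilon}$$
is a nonnegative supermartingale. With $T_\infty=\lim T_n$, it follows that
$$\mathbf ET_\nu\le\mathbf E\sum_{i<\nu}|Z_{T_i}|^{\theta+4\varepsilon}\le C|x-y|^{1-H},$$
$$\mathbf P(\nu<\infty,\ |Z_{T_\nu}|\ge r_0)\le C|x-y|^{1-H}.$$
By (6), we also have
$$\mathbf P(X_{T_\nu}\notin U_0)\le C\,\mathbf E|\Phi(X_{T_\nu})-\Phi(x)|^2\le C\,\mathbf ET_\nu.$$

On $\{\nu=\infty\}$ the series above converges. Thus $T_\infty<\infty$ and $Z_{T_\infty}=0$. The solutions agree afterwards, by pathwise uniqueness. Therefore
$$\mathbf P(X_t^x\ne X_t^y)\le\mathbf P(\nu<\infty)+\mathbf P(T_\nu>t)\le C(1+t^{-1})|x-y|^{1-H}.$$
This proves (S). ∎

## 7. The case $\Lambda>0$

Fix $x$, and choose the chart and $U_0$ with $x\in U_0$. Put $f=f_\theta$. By (8) and (13), every step with $r\le r_0$ satisfies
$$\mathbf Ef(Z_\tau)-f(z)\ge c\,\mathbf E\tau. \tag{21}$$
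Since $f\asymp|z|^\theta$, there is $K>1$ such that, for every $\rho>0$,
$$f(z')-f(z)\ge\rho^\theta\quad\text{whenever }|z|\le\rho\text{ and }|z'|=K\rho. \tag{22}$$

We give the two particles independent noises when they are very close. We then show that the total time for which this is needed tends to zero.

### An approximate coupling

For $\rho<r_0/K$, we construct solutions of the globally defined equations
$$d\Phi(X)=J(X)\,dW,\qquad d\Phi(Y)=J(Y)\,dW',\qquad X_0=Y_0=x. \tag{23}$$
Start with $T_0=0$. At time $T_n$, use the first applicable rule.

1. If $X_{T_n}\notin U_0$ or $|Z_{T_n}|\ge r_0$, set $dW'=dW$ forever.
2. If $|Z_{T_n}|\le\rho$, use independent noises until $|Z|=K\rho$. Call this an *independent phase*.
3. Otherwise, set $dW'=dW$ and perform one step.

In cases 2 and 3, $T_{n+1}$ is the end of the phase or step. In the coordinates $(\Phi(X),\Phi(Y))$, each rule prescribes an Itô equation with bounded continuous coefficients. Such an equation has a weak solution for every initial law. We concatenate these solutions using regular conditional distributions. We check below that the switching times do not accumulate.

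During an independent phase, the martingale $\Phi(X)-\Phi(Y)$ has norm at most $2K\rho$. The trace of its quadratic variation grows at rate at least $2(3/4)^2>1$. The conditional expected duration of the phase is therefore at most $4K^2\rho^2$.

For $K\rho<r\le r_0$, let $\nu_r$ be the first index with $X_{T_n}\notin U_0$ or $|Z_{T_n}|\ge r$. Until then, $|Z|\le2r$. Let $N_r$ be the number of independent phases before this index. Let $T_r^{\rm ind}$ and $T_r^{\rm step}$ be the total times spent before it in independent phases and in steps.

Sum (21) and (22) up to $n\wedge\nu_r$ and let $n\to\infty$. This gives
$$c\,\mathbf ET_r^{\rm step}+\rho^\theta\,\mathbf EN_r\le\sup_{|z|\le2r}f(z)\le Cr^\theta.$$
Each step has conditional expected duration at least $t_\rho/2$. Hence $\mathbf E\nu_r<\infty$, and the construction is defined for all time. By Lévy's characterization, $W$ and $W'$ are Brownian motions in the joint filtration.

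Since $2-\theta=2H$, we also obtain, uniformly in $\rho$,
$$\mathbf ET_r^{\rm ind}\le4K^2\rho^2\,\mathbf EN_r\le C\rho^{2H}r^\theta,\qquad\mathbf ET_{\nu_r}\le Cr^\theta. \tag{24}$$
Taking $r=r_0$, Doob's inequality gives
$$\mathbf E\sup_{t\ge0}|W_t-W'_t|^2\le C\rho^{2H}. \tag{25}$$

### Passage to the limit

The process $(\Phi(X),\Phi(Y),W,W')$ is a continuous martingale whose quadratic variation is Lipschitz in time, uniformly in $\rho$. Its laws are therefore tight. Take a limit along a sequence $\rho\to0$. The coefficients are bounded and continuous, so convergence of stochastic integrals [KP] shows that the limit satisfies (23), with Brownian motions in the joint filtration. By (25), $W=W'$ in the limit.

The functional
$$\tau_r^*=\inf\{t:|X_t-Y_t|\ge r\text{ or }X_t\notin U_0\}$$
is the hitting time of a closed set, so it is lower semicontinuous on path space. Before the limit, $\tau_r^*\le T_{\nu_r}$. Hence (24) gives $\mathbf E\tau_r^*\le Cr^\theta$ for the limiting pair and every $r\in(0,r_0]$. This is (2).

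As $r\downarrow0$, it follows that $\tau_r^*\downarrow0$ almost surely. The exit time of $X$ from $U_0$ is positive. Thus $X$ and $Y$ differ at arbitrarily small times, almost surely.

By Lemma 5, both processes solve (1) up to $\tau_{r_0}^*$. Continue them from their positions at that time using Proposition 6, taking the continuations conditionally independent given a common Brownian motion. This gives the two solutions required in (W).

Finally, suppose that some solution from $x$ satisfied $X|_{[0,t]}=\mathfrak F(W)$ for a measurable map $\mathfrak F$ and some $t>0$. By uniqueness of the joint law, every solution from $x$ would satisfy the same identity. Our two solutions would then agree on $[0,t]$, a contradiction. This proves (W) and completes the proof of Theorem 2. ∎

### Proof of Corollary 4

For part 1, take a sample of the isotropic fractional drift with $\wp=0$, choosing $H$ and $\alpha$ greater than $1-\beta$. Replace $b$ by $b'=\operatorname{div}(\chi\Psi)$, where $\chi\in C_c^\infty$ equals one on $B(0,2)$. This drift is divergence-free, compactly supported, and belongs to $C^{\alpha-1}$. It therefore belongs to all the stated spaces.

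Small charts around points of $B(0,1)$ are charts for both $b$ and $b'$, and Proposition 6 applies to $b'$. The pair constructed above can thus be continued as solutions with drift $b'$. The same uniqueness-in-law argument excludes a strong solution.

For part 2, take $\wp=0$ and $H>\alpha\ge\gamma$, and put $\sigma=J\circ\Phi^{-1}$. The limiting pair in (23) gives two instantly separating solutions of $d\xi=\sigma(\xi)dW$ from any point of the open set $\Phi(U_0)$. This equation has joint uniqueness in law, so it has no strong solution from those points. Brownian scaling preserves that conclusion. In the rescaled coordinate of Lemma 5, $\|\sigma-I\|_{C^\alpha}=O(\varrho^\alpha)$, which can be made arbitrarily small. ∎
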